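# Partial and inverse Hamiltonian reduction of W-algebras at every level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a criterion, valid in every Lie type, under which the Virasoro-type reduction of a W-algebra is another W-algebra tensored with βγ-systems. The result holds at every level and for every Kazhdan–Lusztig module. It includes cohomology vanishing and an inverse Hamiltonian reduction. In type A it connects any two comparable nilpotent orbits. The same method proves the conjectures on iterated hook-type reductions in all classical types. An example in $\mathfrak{sp}_6$ shows that the criterion cannot be dropped, and disproves the Virasoro-type conjecture of Fasquel, Kovalchuk and Nakatsuka in its original form.

## 1. Introduction

### 1.1 Notation

Let $\mathfrak g$ be a complex semisimple Lie algebra with a nondegenerate invariant form $(\ ,\ )$. A level $k$ is any invariant symmetric form, so a complex number if $\mathfrak g$ is simple. Put $V=V^k(\mathfrak g)$. Let $\mathrm{KL}=\mathrm{KL}^k(\mathfrak g)$ be the category of $V$-modules that are sums of finite-dimensional $\mathfrak g[t]$-submodules and admit a grading in which $a_{(n)}$ has degree $-n$ for $a\in\mathfrak g$.

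Let $(e,2x,f)$ be an $\mathfrak{sl}_2$-triple, possibly zero, with centralizer $\mathfrak g^\natural$. Write $\mathbb O_f$ for the orbit of $f$ and $H_f$ for Drinfeld–Sokolov reduction. Then $\mathcal W^k(\mathfrak g,f)=H_f(V)$, and $\mathcal W_k(\mathfrak g,f)$ is its simple quotient.

A semisimple $S\in\mathfrak g$ is *rational* if its eigenvalues are rational. For an $S$-stable space $U$, we write $U(S\ge s)$, $U(S=s)$ and so on for the corresponding sums of eigenspaces.

We write $\beta\gamma^r$ for $r$ copies of the βγ-system and $\Pi$ for the half-lattice vertex algebra. If $G(z)G(w)\sim0$, the *Virasoro-type reduction* of a module $N$ is
$$H_G(N)=H\big(N\otimes\Lambda,\ ((G+1)\varphi^*)_{(0)}\big),$$
where $\Lambda$ is the $bc$-system generated by $\varphi,\varphi^*$.

Each functor $F$ that we consider on $\mathrm{KL}$ sends vertex algebras $A\in\mathrm{KL}$ over $V$ to vertex (super)algebras, and $A$-modules to $F(A)$-modules. We write $F\simeq F'$ for a natural isomorphism that respects these algebra and module structures.

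### 1.2 Previous results

Inverse reduction goes back to Semikhatov [S] and Adamović [Ad]. Partial or inverse reductions for hook partitions in type A are in [MR, Fe], and small ranks are treated in [CFLN, FFFN]. The strongest general results I know are the following.

- Fasquel, Kovalchuk and Nakatsuka [FKN, Theorems A and B] treat the partitions $[N,M]$ in type A, $[N^2,1]$ in type B, and $[N^2]$ in types C and D. They identify $H_G^0H_f$ on $\mathrm{KL}$ at generic level, and construct the inverse reduction at all levels. For the vacuum module they obtain the reduction at all levels in some of these cases, and expect it in the rest.
- Genra and Juillard [GJ] prove reduction by stages for the vacuum module at all levels, under compatibility conditions on two good gradings.
- Butson and Nair [BN] prove partial and inverse reduction throughout type A, including modules. They work at generic level with $\hbar$-adic vertex algebras.
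- Fasquel and Nakatsuka [FN] give a criterion for even good gradings at generic level. It covers all adjacent orbits in type A.

### 1.3 New results

The level $k$ is arbitrary, and may be critical, unless stated otherwise.

**Theorem 1.** Let $Z\in\mathfrak g^\natural$ be rational semisimple and put $S=x+Z$. Assume
$$\mathfrak g^f(S\ge1)=\mathbb Cu,\qquad [S,u]=u\ne0.\tag{V}$$
Let $G\in\mathcal W^k(\mathfrak g,f)$ be the generator corresponding to $u$. Let $f_0$ span the line $\mathfrak g^e(S=-1)$, and put
$$f'=f+f_0,\qquad r=\tfrac12(\dim\mathbb O_{f'}-\dim\mathbb O_f)-1.$$
Then $G(z)G(w)\sim0$, and the following hold.

(a) On $\mathrm{KL}$ we have $H_G^iH_f=0$ for $i\neq0$, and $H_G^0H_f\simeq H_{f'}\otimes\beta\gamma^r$.

(b) There is an embedding of vertex algebras
$$\mathcal W^k(\mathfrak g,f)\hookrightarrow\mathcal W^k(\mathfrak g,f')\otimes\beta\gamma^r\otimes\Pi.$$
For $M\in\mathrm{KL}$ there is a compatible natural map $H_f(M)\to H_{f'}(M)\otimes\beta\gamma^r\otimes\Pi$. Its kernel consists of the vectors killed by a power of $G_{(-1)}$.

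(c) Let $\mathfrak g$ be simple and $k\ne-h^\vee$. If $G_{(-1)}^n1\ne0$ in $\mathcal W_k(\mathfrak g,f)$ for all $n$, then $H_G(\mathcal W_k(\mathfrak g,f))\cong\mathcal W_k(\mathfrak g,f')\otimes\beta\gamma^r$, and the embedding in (b) descends to the simple quotients. Otherwise $H_G(\mathcal W_k(\mathfrak g,f))=0$.

Condition (V) says that, for some conformal grading, $G$ has weight $0$ and all other generators have positive weight. For example, it holds in any type when $\mathfrak g^\natural$ contains a minimal nilpotent element $u$ of $\mathfrak g$. Indeed, complete $u$ to a triple $(u,2Z,f_0)$ in $\mathfrak g^\natural$; then $\mathfrak g(Z\ge1)=\mathbb Cu$.

The affine vertex algebra of $[\mathfrak g^\natural,\mathfrak g^\natural]$ acts on $H_f(M)$, so one can also apply a second Drinfeld–Sokolov reduction.

**Theorem 2.** Let $(e_0,2x_0,f_0)$ be an $\mathfrak{sl}_2$-triple in $\mathfrak g^\natural$, let $\mathbb O_0$ be the orbit of $f_0$ in $\mathfrak g^\natural$, and put $S=x+x_0$. If $\mathfrak g^f(S\ge1)\subset\mathfrak g^\natural$, then on $\mathrm{KL}$
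$$H_{f_0}H_f\simeq H_{f+f_0}\otimes\beta\gamma^r,\qquad 2r=\dim\mathbb O_{f+f_0}-\dim\mathbb O_f-\dim\mathbb O_0 .$$
If $\mathfrak g^f(S>0)\subset\mathfrak g^\natural$, then $r=0$.

**Corollary 3.** Theorem 1 applies to the following changes of two Jordan blocks, the other blocks being unchanged:

1. $(a,b)\to(a+1,b-1)$ in $\mathfrak{sl}_n$, for any two parts $a\ge b\ge1$;
2. $(a,a)\to(a+1,a-1)$ in $\mathfrak{so}_n$ with $a$ even, or in $\mathfrak{sp}_n$ with $a$ odd;
3. $(a,a)\to(a+2,a-2)$ in $\mathfrak{so}_n$ with $a\ge3$ odd, or in $\mathfrak{sp}_n$ with $a$ even, provided $a$ occurs exactly twice.

In particular, Theorems A and B of [FKN] hold at every level, with cohomology vanishing. Moreover, let $\lambda\le\mu$ be any partitions of $n$. At every level, $H_{f_\mu}$ is obtained from $H_{f_\lambda}$ by a sequence of rank-one BRST reductions, and for some $p,q$ there is an embedding
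$$\mathcal W^k(\mathfrak{sl}_n,f_\lambda)\hookrightarrow\mathcal W^k(\mathfrak{sl}_n,f_\mu)\otimes\beta\gamma^p\otimes\Pi^{\otimes q},\qquad 2(p+q)=\dim\mathbb O_\mu-\dim\mathbb O_\lambda .$$

**Corollary 4.** Let $\mathfrak g=\mathfrak g(U)$ be $\mathfrak{sl}(U)$, $\mathfrak{so}(U)$ or $\mathfrak{sp}(U)$. Let $U=U_1\oplus\dots\oplus U_\ell$, orthogonally in the last two cases. Let $f_i\in\mathfrak g(U_i)$ be nilpotent, with every Jordan block of $f_i$ at least as large as every block of $f_{i+1}$. Regard $f_i$ as an element of $\mathfrak g(U_i\oplus\dots\oplus U_\ell)$. Then on $\mathrm{KL}$, at every level,
$$H_{f_\ell}\cdots H_{f_1}\simeq H_{f_1+\dots+f_\ell}.$$

This proves [CFLN, Conjecture A], its orthosymplectic version ([CKL], [FKN, Conjecture 3.2]), and [GJ, Conjecture 4].

Theorem 1 is a corrected form of [FKN, Conjecture 3.3], which §8 shows to be false as stated. Outside type A, I do not claim that all comparable orbits are connected by these reductions.

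The proofs deform the nilpotent subalgebra along the gradings $x+tZ$. This idea comes from Brundan and Goodwin [BG] and from root exchange for Whittaker models [GGS]. The subquotient in Lemma 2.2 is a form of the intermediate complex of [AKM, GJ]. Here each step is an exact tensor factorization of a complex, so no condition on the level arises. The view of inverse reduction as localization also appears in [BN].

## 2. Three lemmas

Call a field $a$ *locally nilpotent* on a module if each $a_{(n)}$ with $n\ge0$ is a locally nilpotent operator. For a symplectic space $(E,\omega)$, let $\Phi(E)$ be the βγ-system with $[\Phi_v{}_\lambda\Phi_w]=\omega(v,w)$. The algebra $\Pi$ is generated by Heisenberg fields $c,D$ and by $y^n=e^{nc}$ for $n\in\mathbb Z$, with
$$[D_\lambda c]=\lambda,\qquad [D_\lambda D]=[c_\lambda c]=0,\qquad [D_\lambda y^n]=ny^n,\qquad \partial y=cy .$$

For an $F$-module $N$, let $N^F$ be the joint kernel of all $a_{(n)}$ with $a\in F$ and $n\ge0$. The following lemma is standard.

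**Lemma 2.1.** The map $F\otimes N^F\to N$, $a\otimes v\mapsto a_{(-1)}v$, is an isomorphism of $F$-modules in each of these cases.

1. $F$ is a tensor product of βγ- and $bc$-systems whose generators are locally nilpotent on $N$.
2. $F=\Pi$, $c_{(0)}=0$, $D_{(0)}$ is diagonalizable with integer eigenvalues, and $c_{(n)},D_{(n)}$ are locally nilpotent for $n\ge1$.

*Proof.* Case 1 is the algebraic Stone–von Neumann theorem. In case 2 that theorem gives $N=\mathrm{Fock}\otimes\Omega$, where $\Omega$ is the joint kernel of the positive modes of $c$ and $D$. The commutation relations and $\partial y=cy$ give
$$y(z)=\exp\Big(\sum_{n>0}c_{(-n)}\frac{z^n}n\Big)\exp\Big(-\sum_{n>0}c_{(n)}\frac{z^{-n}}n\Big)\,Y .$$
Here $Y$ is an invertible operator on $\Omega$, independent of $z$, with $[D_{(0)},Y]=Y$. Hence $\Omega=\mathbb C[Y^{\pm1}]\otimes\ker D_{(0)}|_\Omega$, and this kernel is $N^\Pi$. ∎

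If $F$ is a subalgebra of $B$, the lemma gives $B=F\otimes B^F$ as vertex algebras, compatibly with $B$-modules.

For $\gamma\in B$ with $[\gamma_\lambda\gamma]=0$, put
$$N_\gamma=N'\Big/\sum_{n<0}\gamma_{(n)}N',\qquad N'=\bigcap_{n\ge0}\ker\gamma_{(n)} .$$
Then $B_\gamma$ is a vertex algebra and $N_\gamma$ is a $B_\gamma$-module. We use the same notation for several mutually commuting fields. If $(\beta,\gamma)$ is a βγ-pair of locally nilpotent fields, Lemma 2.1 gives natural isomorphisms
$$N_\beta\cong N^{\beta\gamma}\cong N_\gamma .\tag{2.1}$$

Let $\mathfrak u$ be a nilpotent Lie algebra. A *moment map* is a linear map $\mu:\mathfrak u\to B$ with $[\mu(a)_\lambda\mu(b)]=\mu([a,b])$. Let $\Lambda(\mathfrak u)$ be the ghost system, with generators $\varphi_a$ for $a\in\mathfrak u$ and $\varphi^i$ dual to a basis $a_i$. Let $H(\mathfrak u;N)$ be the cohomology of $N\otimes\Lambda(\mathfrak u)$ for $d=(Q_{\mathfrak u})_{(0)}$, where
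$$Q_{\mathfrak u}=\sum_i\mu(a_i)\varphi^i-\tfrac12\sum_{i,j}\varphi^i\varphi^j\varphi_{[a_i,a_j]} .$$
If $\mathfrak u=\mathfrak l\rtimes\mathfrak a$, then
$$Q_{\mathfrak u}=Q_{\mathfrak l}+Q_{\mathfrak a}.\tag{2.2}$$
Here $Q_{\mathfrak a}$ uses the moment map $a\mapsto\mu(a)+\mathrm{gh}(a)$, where $\mathrm{gh}(a)\in\Lambda(\mathfrak l)$ is the quadratic element implementing $\operatorname{ad}a$.

**Lemma 2.2 (gauge fixing).** Let $\gamma\in B$ be even, with $[\gamma_\lambda\gamma]=0$ and $[\mu(a)_\lambda\gamma]=\xi(a)$ for some $\xi\in\mathfrak u^*$. Let $q\in\mathfrak u$ satisfy $\xi(q)=1$, and put $\mathfrak l=\ker\xi$. If $\gamma$ and $\mu(q)$ are locally nilpotent on $N$, there is a natural isomorphism
$$H(\mathfrak u;N)\cong H(\mathfrak l;N_\gamma).$$
It respects vertex algebra and module structures when the hypotheses also hold for $B$.

*Proof.* The Jacobi identity gives $\xi([\mathfrak u,\mathfrak u])=0$, so $\mathfrak u=\mathfrak l\rtimes\mathbb Cq$. Thus $Q_{\mathfrak u}=Q_{\mathfrak l}+\beta\varphi^q$ with $\beta=\mu(q)+\mathrm{gh}(q)$. Since $\operatorname{ad}q$ is nilpotent, $[\beta_\lambda\beta]=0$ and $\beta$ is locally nilpotent. Also $[\beta_\lambda\gamma]=1$. So $\beta,\gamma,\varphi_q,\varphi^q$ generate a $\beta\gamma$–$bc$ system $K$, and
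$$d\gamma=\varphi^q,\qquad d\varphi_q=\beta .$$
As a complex, $K$ is the symmetric algebra of an acyclic complex, so $H(K)=\mathbb C$.

Put $C=N\otimes\Lambda(\mathfrak u)$. Since $K$ is $d$-stable, Lemma 2.1 gives $C=K\otimes C^K$ as complexes. Hence $C^K\hookrightarrow C$ is a quasi-isomorphism, and $C^K\to C_{\gamma,\varphi^q}$ is an isomorphism.

In the original factorization of $C$ we have $C_{\gamma,\varphi^q}=N_\gamma\otimes\Lambda(\mathfrak l)$. On the joint kernel of the nonnegative modes of $\gamma$ and $\varphi^q$, the operator $(\beta\varphi^q)_{(0)}$ equals $\sum_{n\ge0}\varphi^q_{(-n-1)}\beta_{(n)}$. These $\beta_{(n)}$ preserve that kernel, so the operator vanishes on the quotient. The induced differential is therefore $(Q_{\mathfrak l})_{(0)}$. Both maps out of $C^K$ respect all products. ∎

**Lemma 2.3 (two steps).** Let $C$ be a dg module over a dg vertex algebra, with a moment map from $\mathfrak a$ to the degree-zero cocycles of the algebra. Suppose that $H^q(C)=0$ for $q\ne0$, and that $H^p(\mathfrak a;dC^q)=0$ for all $p>0$ and all $q$. Then the cohomology of the total complex $C\otimes\Lambda(\mathfrak a)$ is naturally $H(\mathfrak a;H^0(C))$. The isomorphism respects algebra and module structures.

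*Proof.* The maps $C\hookleftarrow\tau_{\le0}C\twoheadrightarrow H^0(C)$ respect products and the moment map. We show that they remain quasi-isomorphisms after totalization. For bounded complexes, totalization preserves quasi-isomorphisms, since a bounded acyclic complex is a finite extension of complexes $N\xrightarrow{\sim}N$.

The cokernel of the first map is acyclic and bounded below. It is an increasing union of bounded acyclic complexes, so its total complex is acyclic.

The kernel of the second map is $[\cdots\to C^{-2}\to C^{-1}\to dC^{-1}]$. It is the increasing union of its parts $R_n$ in degrees $\ge-n$. The bounded complex $R_n$ has cohomology $dC^{-n-1}$ in degree $-n$ only. So its total complex has $i$-th cohomology $H^{i+n}(\mathfrak a;dC^{-n-1})$, which vanishes for $n>-i$. Now pass to the direct limit. ∎

## 3. Inverting a Virasoro-type reduction

Let $A$ be a vertex algebra with even elements $G,J$ such that
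$$[G_\lambda G]=0,\qquad [J_\lambda G]=mG,\qquad [J_\lambda J]=\ell\lambda,$$
where $m$ is a positive integer and $\ell\in\mathbb C$. Call a module *tame* if $G$ is locally nilpotent, the operators $J_{(n)}$ with $n\ge1$ are locally nilpotent, and $J_{(0)}$ is diagonalizable with integer eigenvalues. Assume $A$ is tame.

Write $N[G^{-1}]$ for the localization of the vector space $N$ at the operator $G_{(-1)}$. The operator $\exp(2\pi iJ_{(0)}/m)$ fixes $G$, so it induces an automorphism $\theta$ of $H_G(N)$.

**Proposition 3.1.** Let $N$ be tame.

1. $H^i_G(N)=0$ for $i\ne0$.
2. There is a natural map $\iota:N\to H_G(N)\otimes\Pi$ that respects algebra and module structures, with $\iota(G)=-y^m$. It identifies $N[G^{-1}]$ with the fixed points of $\theta^{-1}\otimes\exp(2\pi iD_{(0)}/m)$.
3. If $A$ is simple, then $H_G(A)$ has no nonzero proper $\theta$-stable ideal.

*Proof.* We compute in two ways the cohomology $T(N)$ of
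$$C=N\otimes\Pi\otimes\Lambda,\qquad Q=(G+y^m)\varphi^* .$$

*First computation.* Put
$$D'=D+J+m\,{:}\varphi\varphi^*{:}-\tfrac12(\ell+m^2)c .$$
The fields $D',c,y^{\pm1}$ satisfy the relations of $D,c,y^{\pm1}$ and generate a copy $\Pi'$ of $\Pi$. They commute with $Q$, since $G$ and $y^m$ have $D'$-charge $m$ and $\varphi^*$ has charge $-m$. By Lemma 2.1, $C=\Pi'\otimes C^{\Pi'}$, with $d$ acting on the second factor.

Let $\mathcal O$ be the commutative vertex algebra generated by $y^{\pm1}$. The joint kernel of the $c_{(n)}$ with $n\ge1$ equals both $\mathcal O\otimes C^{\Pi'}$ and $N\otimes\mathcal O\otimes\Lambda$. Divide by the differential ideal generated by $y-1$. This identifies $C^{\Pi'}$ with $N\otimes\Lambda$, and $Q$ with $(G+1)\varphi^*$. Thus
$$T(N)\cong H_G(N)\otimes\Pi,$$
compatibly with products. Since $D_{(0)}\equiv D'_{(0)}-J_{(0)}$ modulo $m$, the automorphism $\exp(2\pi iD_{(0)}/m)$ of $T(N)$ becomes the one in part 2.

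*Second computation.* Let $\Pi_0\cong\Pi$ be the subalgebra generated by $D,c,y^{\pm m}$. Then $\Pi=\bigoplus_{j=0}^{m-1}Y^j\Pi_0$, where the shift operator $Y$ of Lemma 2.1 commutes with $d$.

By bosonization [FMS], $\Pi_0$ contains a βγ-system with $\gamma=y^m$, and $\Pi_0$ is its localization at $\gamma_{(-1)}$. To see the last point, filter by the degree in $D$. The inclusion then becomes $\mathbb C[\partial^n\beta,\partial^n\gamma]_{n\ge0}\subset\mathbb C[\partial^n\beta,\partial^n\gamma]_{n\ge0}[\gamma^{-1}]$.

Apply Lemma 2.2 with moment map $G+\gamma$ and gauge-fixing field $-\beta$. It gives $H(N\otimes\beta\gamma\otimes\Lambda)\cong N$, in degree zero. Here $\gamma$ acts as $-G$, because $G+\gamma=d\varphi$. Let $\iota$ be induced by $\beta\gamma\subset\Pi$.

Localization is exact, so the summand of $T(N)$ coming from $\Pi_0$ is $N[G^{-1}]$. The other summands are isomorphic to it through $Y^j$. This proves parts 1 and 2.

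For part 3, let $I\ne0$ be a $\theta$-stable ideal, and choose a $\theta$-eigenvector $h\in I$. For suitable $n$, the element $h\otimes y^n$ lies in $A[G^{-1}]$. A power of the invertible operator $G_{(-1)}$ carries it to a nonzero element of $\iota(A)\cap(I\otimes\Pi)$. Simplicity of $A$ gives $1\in I$. ∎

## 4. Changing the nilpotent subalgebra

### 4.1 Data

For $f\in\mathfrak g$ put $\omega_f(a,b)=(f,[a,b])$. A *datum* is a pair $(\mathfrak u,f)$, where $\mathfrak u\subset\mathfrak g$ is a subalgebra of nilpotent elements and the radical $\mathfrak r$ of $\omega_f|_{\mathfrak u}$ contains $[\mathfrak u,\mathfrak u]$. Then
$$\mu(a)=a+(f,a)+\Phi_a\in V\otimes\Phi(\mathfrak u/\mathfrak r)$$
is a moment map. Denote the complex $M\otimes\Phi(\mathfrak u/\mathfrak r)\otimes\Lambda(\mathfrak u)$ by $C(\mathfrak u,f;M)$, and its cohomology functor on $\mathrm{KL}$ by $H(\mathfrak u,f)$. All the fields $\mu(a)$ are locally nilpotent on this complex. Put
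$$\delta(\mathfrak u)=\tfrac12(\dim\mathfrak u+\dim\mathfrak r).$$
By definition [KRW], $H_f=H(\mathfrak g(x>0),f)$. This datum has $\delta=\frac12\dim\mathbb O_f$.

Suppose $v\in\mathfrak g$ normalizes $\mathfrak u$ and $(f,[v,\mathfrak u])=0$. Put
$$\hat v=v+\mathrm{gh}(v)+\sigma(v),$$
where $\sigma(v)\in\Phi(\mathfrak u/\mathfrak r)$ is the quadratic element implementing $\operatorname{ad}v$. Then $\hat v$ is a cocycle. Indeed, the constant term of $[\hat v_\lambda Q]$ vanishes by invariance. The linear term consists of trace forms evaluated on $v$ and $\mathfrak u$, which vanish by Lie's theorem for $\mathbb Cv+\mathfrak u$. The fields $\hat v$ satisfy affine relations at some invariant level. For $H_f$ they give the currents of $\mathfrak g^\natural$.

Suppose $S$ is rational semisimple, normalizes $\mathfrak u$, and satisfies $[S,f]=-f$. Then $C(\mathfrak u,f;V)$ has a conformal grading $\Delta_S$ preserved by $d$. For $a$ of $S$-degree $s$, the generators $a,\Phi_a,\varphi_a$ have weight $1-s$, and the dual ghost has weight $s$. A grading on $M$, shifted by $-S_{(0)}$, gives a compatible grading on $C(\mathfrak u,f;M)$.

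We use three published results, each valid at every level.

- **(K1)** [KW] $\mathcal W^k(\mathfrak g,f)$ is freely generated by fields $J^v$, for $v$ in a basis of $\mathfrak g^f$. The map $v\mapsto J^v$ can be chosen $\mathfrak g^\natural$-equivariant. If $v$ has $x$-degree $s$, then $J^v$ has $\Delta_x$-weight $1-s$.
- **(K2)** [Ar, §4] $H_f^i(M)=0$ for $i\neq0$ and $M\in\mathrm{KL}$.
- **(K3)** [DK, Ar, GG] The associated graded of $\mathcal W^k(\mathfrak g,f)$ for the Li filtration is the ring of functions on the arc space of the slice $\Sigma_f=f+\mathfrak g^e$. Its $C_2$-algebra is the Poisson algebra $\mathbb C[\Sigma_f]$. The Poisson rank at a point $w$ is $\dim\mathbb O_w-\dim\mathbb O_f$.

These are usually stated for simple $\mathfrak g$. In general, (K1) and (K3) follow by taking tensor products. For (K2), one passes to direct limits of finitely generated graded modules, and treats one simple factor at a time using Lemma 2.3.

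**Lemma 4.1 (exchange).** Let $(\mathfrak u,f)$ be a datum, and let $\mathfrak l$ be any subspace with $\mathfrak r\subset\mathfrak l\subset\mathfrak u$. Put $L=\mathfrak l/\mathfrak r$. Let $E_1=L^\perp/(L\cap L^\perp)$, with the form $-\omega_f$. Then $(\mathfrak l,f)$ is a datum, and
$$H(\mathfrak l,f)\simeq H(\mathfrak u,f)\otimes\Phi(E_1),\qquad \tfrac12\dim E_1=\delta(\mathfrak u)-\delta(\mathfrak l).$$
The isomorphism can be chosen to preserve any commuting family of gradings $\Delta_S$ for which $\mathfrak u$ and $\mathfrak l$ are graded.

*Proof.* The first assertion follows from $[\mathfrak u,\mathfrak u]\subset\mathfrak r$, and the dimension formula is linear algebra. Put
$$E=(\mathfrak u/\mathfrak r)\oplus E_1,\qquad I=\{(v,\bar v):v\in L^\perp\}.$$
Then $I$ is isotropic. Pairing with $I$ gives a surjection $\mathfrak u\to I^*$ with kernel $\mathfrak l$.

The right side of the asserted isomorphism is $H(\mathfrak u;M\otimes\Phi(E))$. Apply Lemma 2.2 successively to the fields $\Phi_v$, for $v$ in a homogeneous basis of $I$. Since $\Phi(E)_{\Phi_v}=\Phi(v^\perp/\mathbb Cv)$, the result is $H(\mathfrak l;M\otimes\Phi(I^\perp/I))$. The map $L\to I^\perp/I$ has kernel $L\cap L^\perp$, and is onto by dimension. So the result is $H(\mathfrak l,f)$. ∎

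### 4.2 Deformation

Given a triple and a rational semisimple $Z\in\mathfrak g^\natural$, put
$$\mathfrak p=[e,\mathfrak g],\qquad S_t=x+tZ,\qquad \mathfrak u_t=\mathfrak p(S_t\ge\tfrac12).$$
We have $\mathfrak g=\mathfrak p\oplus\mathfrak g^f$ and $(\mathfrak p,\mathfrak g^e)=0$, and $\mathfrak p$ is stable under $x$ and $\mathfrak g^\natural$.

The form $\omega_f$ pairs $\mathfrak p(S_t=s)$ perfectly with $\mathfrak p(S_t=1-s)$. So its radical on $\mathfrak u_t$ is $\mathfrak p(S_t>\frac12)$, and the dimensions of this radical and of $\mathfrak u_t$ add up to $\dim\mathbb O_f$. For $t'$ near $t$ we have
$$\mathfrak p(S_t>\tfrac12)\subset\mathfrak u_{t'}\subset\mathfrak u_t.\tag{4.1}$$

**Lemma 4.2.** If $t_1\ge0$ and $\mathfrak g^f(S_{t_1}\ge1)=0$, then $(\mathfrak u_{t_1},f)$ is a datum and $H(\mathfrak u_{t_1},f)\simeq H_f$. The isomorphism preserves $\Delta_x$ and $\Delta_{x+Z}$, and hence the $Z$-weight.

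*Proof.* Let $0\le t\le t_1$. Since $x\le0$ on $\mathfrak g^f$, we have $\mathfrak g^f(S_t\ge1)=0$. Hence
$$[\mathfrak u_t,\mathfrak u_t]\subset\mathfrak g(S_t\ge1)\subset\mathfrak p(S_t>\tfrac12).$$
So $(\mathfrak u_t,f)$ is a datum with $\delta=\frac12\dim\mathbb O_f$. By (4.1) and Lemma 4.1, the class of $H(\mathfrak u_t,f)$ under $\simeq$ is locally constant in $t$, and hence constant. Finally $\mathfrak u_0=\mathfrak g(x>0)$. ∎

**Proposition 4.3.** Let $S$ be rational semisimple with $[S,f']=-f'$. Let $\mathfrak n$ be an $S$-stable subspace with
$$\mathfrak g(S\ge1)\subset\mathfrak n\subset\mathfrak g(S\ge\tfrac12),\qquad \mathfrak n\cap\mathfrak g^{f'}=0 .$$
Then $(\mathfrak n,f')$ is a datum, and $H(\mathfrak n,f')\simeq H_{f'}\otimes\beta\gamma^r$ with $r=\frac12\dim\mathbb O_{f'}-\delta(\mathfrak n)$.

*Proof.* It is a datum for degree reasons. In this proof, subscripts on subspaces denote $S$-degrees, $\omega=\omega_{f'}$, and we omit $f'$ from $H(\,\cdot\,,f')$. For $\frac12\le s<1$, let $\beta\gamma_s$ be the βγ-system in which $\beta$ has weight $s$ and $\gamma$ has weight $1-s$.

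*Step 1: removing the degrees below 1.* Put $n_s=\dim\mathfrak n_s$ for $\frac12<s<1$, and $n_{1/2}=\dim\mathfrak n_{1/2}-\frac12\operatorname{rk}\omega|_{\mathfrak n_{1/2}}$. We claim that
$$H(\mathfrak g_{\ge1})\simeq H(\mathfrak n)\otimes\bigotimes_s\beta\gamma_s^{\,n_s},\tag{4.2}$$
compatibly with $\Delta_S$.

The space $\mathfrak n_{1/2}$ meets the radical $\mathfrak g^{f'}_{1/2}$ of $\omega|_{\mathfrak g_{1/2}}$ trivially. So it is coisotropic in a symplectic subspace $E\subset\mathfrak g_{1/2}$ of dimension $2n_{1/2}$. Apply Lemma 4.1 to the datum $\mathfrak n_{>1/2}\oplus E$ and its two subspaces $\mathfrak n$ and $\mathfrak n_{>1/2}$. This gives $H(\mathfrak n_{>1/2})\simeq H(\mathfrak n)\otimes\beta\gamma_{1/2}^{\,n_{1/2}}$.

We may now suppose that the lowest degree $s$ of $\mathfrak n$ lies in $(\frac12,1)$. Write $\mathfrak n=\mathfrak l\oplus\mathbb Cp$, with $\mathfrak l$ graded and $p\in\mathfrak n_s$. Since $\mathfrak n\cap\mathfrak g^{f'}=0$, there is $q\in\mathfrak g_{1-s}$ with $\omega(p,q)=1$ and $\omega(\mathfrak l,q)=0$.

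All brackets in $\mathfrak n\oplus\mathbb Cq$ lie in $\mathfrak g_{\ge1}$, so it is a datum with radical $\mathfrak l$. Lemma 4.1, applied to its subspaces $\mathfrak n$ and $\mathfrak l$, gives $H(\mathfrak l)\simeq H(\mathfrak n)\otimes\beta\gamma_s$. Induction on $\dim\mathfrak n$ proves (4.2).

*Step 2: comparison with $H_{f'}$.* By the graded Jacobson–Morozov theorem, there is a triple $(e',2x',f')$ with $e'\in\mathfrak g_1$ and $x'\in\mathfrak g_0$. The element $S-x'$ is rational semisimple and centralizes this triple. Also $\mathfrak g^{f'}_{\ge1}=0$ by hypothesis. By Lemma 4.2, the space $\mathfrak n'=[e',\mathfrak g]_{\ge1/2}$ satisfies $H(\mathfrak n')\simeq H_{f'}$.

Step 1 also applies to $\mathfrak n'$. Its numbers satisfy $n'_s\ge n_s$, because $\mathfrak n'_s$ is a complement to $\mathfrak g^{f'}_s$ in $\mathfrak g_s$. Therefore
$$H(\mathfrak n)\otimes\bigotimes_s\beta\gamma_s^{\,n_s}\simeq H_{f'}\otimes\bigotimes_s\beta\gamma_s^{\,n'_s},\qquad \sum_s(n'_s-n_s)=\delta(\mathfrak n')-\delta(\mathfrak n)=r .$$
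By (K1), the value of the right side on $V$ is *positively graded*: it has no negative weights, and its weight-zero space is $\mathbb C1$.

*Step 3: cancellation.* It remains to cancel the βγ-systems one at a time. Suppose $F_1\otimes\beta\gamma_s\simeq F_2\otimes\beta\gamma_s$, by an isomorphism preserving a positive grading on the common value $B$ at $V$. Let $(\beta_1,\gamma_1)$ and $(\beta_2,\gamma_2)$ be the two pairs in $B$.

For weight reasons, all $[\beta_i{}_\lambda\gamma_j]$ and $[\gamma_i{}_\lambda\gamma_j]$ are scalars. Put $\gamma=\gamma_1+\tau\gamma_2$. Skew-symmetry gives $[\gamma_\lambda\gamma]=0$. For generic $\tau$, both scalars $[\beta_i{}_\lambda\gamma]$ are nonzero.

Let $N$ be the common value at $M$. The nonnegative modes of $\gamma_1$ and $\gamma_2$ commute, so $\gamma$ is locally nilpotent on $N$. By (2.1),
$$F_1(M)\cong N_{\beta_1}\cong N_\gamma\cong N_{\beta_2}\cong F_2(M).$$
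These isomorphisms are natural and respect products and gradings. ∎

## 5. Proof of Theorem 1

The vector $u$ is an eigenvector of both $x$ and $Z$. Its $Z$-weight $j$ is positive, since $x\le0$ on $\mathfrak g^f$. The spaces $\mathfrak g^e$ and $\mathfrak g^f$ are dual, so $f_0$ has $Z$-weight $-j$. Conjugating by $\exp(\mathbb CZ)$, we may assume $(f_0,u)=1$. Note that $[S,f']=-f'$.

By (K1) and (V), the algebra $\mathcal W^k(\mathfrak g,f)$ has no negative $\Delta_S$-weights. Its weight-zero space has basis $G_{(-1)}^n1$, $n\ge0$. Thus $[G_\lambda G]=0$, and $G$ spans the subspace of $\Delta_S$-weight $0$ and $Z$-weight $j$.

**(a)** For $0\le t<1$ we have $\mathfrak g^f(S_t\ge1)=0$. Take $\mathfrak u=\mathfrak u_{1-\varepsilon}$ with $\varepsilon>0$ small. Lemma 4.2 gives $H(\mathfrak u,f)\simeq H_f$. Put $\mathfrak n=\mathfrak u\oplus\mathbb Cu$. By (4.1) and (V),
$$\mathfrak g(S\ge1)\subset\mathfrak n\subset\mathfrak g(S\ge\tfrac12).$$

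We check that $\mathfrak n\cap\mathfrak g^{f'}=0$. Let $v=v_0+\tau u$ commute with $f'$, where $v_0\in\mathfrak p$. Then
$$0=(Z,[f',v])=([Z,f'],v)=-j(f_0,v)=-j\tau,$$
so $v\in\mathfrak p$. Since $f_0$ lowers the $Z$-weight, the component of $v$ of highest $Z$-weight lies in $\mathfrak p\cap\mathfrak g^f=0$. Thus $v=0$.

We have $[u,\mathfrak u]\subset\mathfrak g(S>1)\subset\mathfrak u$, so $\mathfrak n=\mathfrak u\rtimes\mathbb Cu$. On $\mathfrak u$ the functionals $(f',\cdot)$ and $(f,\cdot)$ agree, and $(f',u)=1$. For degree reasons, $u$ lies in the radical of $\omega_{f'}|_{\mathfrak n}$. Hence $\delta(\mathfrak n)=\frac12\dim\mathbb O_f+1$, and Proposition 4.3 gives
$$H(\mathfrak n,f')\simeq H_{f'}\otimes\beta\gamma^r .\tag{5.1}$$
By (2.2),
$$C(\mathfrak n,f';M)=C(\mathfrak u,f;M)\otimes\Lambda,\qquad Q_{\mathfrak n}=Q_{\mathfrak u}+(\hat u+1)\varphi^* .$$

Choose a positive integer $n$ such that $nZ$ has integer eigenvalues on all finite-dimensional $\mathfrak g$-modules. The cocycles $\hat u$ and $J=n\hat Z$ satisfy the relations of §3 with $m=nj$. The central terms in $[\hat u_\lambda\hat u]$ and $[J_\lambda\hat u]$ vanish because $u$ has nonzero $Z$-weight.

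The module $C(\mathfrak u,f;M)$ is tame over the subalgebra generated by $\hat u$ and $J$. So are its coboundaries and its cohomology. By Proposition 3.1(1) and (K2), Lemma 2.3 applies. Together with (5.1), it gives
$$H_{\hat u}\,H(\mathfrak u,f)\simeq H_{f'}\otimes\beta\gamma^r .\tag{5.2}$$

Under $H(\mathfrak u,f)\simeq H_f$, the class of $\hat u$ has the same weights as $G$, so it is a multiple of $G$. This multiple is nonzero, since otherwise the left side of (5.2) would vanish on $V$. Composing with a natural automorphism $\exp(\tau\hat Z_{(0)})$ of $H_f$, we may assume that the class equals $G$. Now (5.2) and (K2) prove (a).

**(b)** Apply Proposition 3.1(2) to $H_f(M)$ and use (a). The kernel of $\iota$ is the kernel of localization at $G_{(-1)}$. On $\mathcal W^k(\mathfrak g,f)$ this operator is injective, because the associated graded algebra in (K3) is a domain.

**(c)** Let $A=\mathcal W_k(\mathfrak g,f)$. If $G_{(-1)}^n1=0$ in $A$ for some $n$, then $\iota(1)=0$, so $H_G(A)=0$. Otherwise $\iota(1)\ne0$. Then $H_G(A)\ne0$, and $\iota$ is injective by simplicity.

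By Proposition 3.1(1), $H_G$ is exact on tame modules. So $H_G(A)$ is a quotient of $\mathcal W^k(\mathfrak g,f')\otimes\beta\gamma^r$. At noncritical level, this algebra is conformal with a positive grading, so it has a unique maximal ideal. That ideal is $\theta$-stable. Its image in $H_G(A)$ is proper, and hence zero by Proposition 3.1(3). Therefore $H_G(A)\cong\mathcal W_k(\mathfrak g,f')\otimes\beta\gamma^r$. Naturality of $\iota$ completes the proof. ∎

## 6. Proof of Theorem 2

Put $f'=f+f_0$, $Z=x_0$, $\mathfrak s=[\mathfrak g^\natural,\mathfrak g^\natural]$ and
$$\mathfrak a=\mathfrak g^\natural(x_0>0),\qquad E=\mathfrak g(x=\tfrac12),\qquad E^\natural=\mathfrak a(x_0=\tfrac12),\qquad \mathfrak n_t=\mathfrak u_t\oplus\mathfrak a .$$

*Step 1: for $0<t<1$, the pair $(\mathfrak n_t,f')$ is a datum and $H(\mathfrak n_t,f')$ is independent of $t$.* Since $x\le0$ on $\mathfrak g^f$, the hypothesis gives
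$$\mathfrak g^f(S_t\ge1)\subset\mathfrak g^f(S\ge1)=\mathfrak a(x_0\ge1).$$
We also have $[\mathfrak u_t,\mathfrak u_t]\subset\mathfrak g(S_t\ge1)$ and $[\mathfrak a,\mathfrak u_t]\subset\mathfrak p(S_t>\frac12)$. Hence
$$[\mathfrak n_t,\mathfrak n_t]\subset\mathfrak r_t:=\mathfrak p(S_t>\tfrac12)\oplus\mathfrak a(x_0\ge1).$$

The element $f_0$ has $S_t$-degree $-t>-1$, so $\omega_{f'}=\omega_f$ on $\mathfrak u_t$. On $\mathfrak a$ we have $\omega_{f'}=\omega_{f_0}$. The two summands are orthogonal, because $[f,\mathfrak a]=0$ and $(f_0,\mathfrak p)=0$. So $\mathfrak r_t$ is the radical, and $\delta(\mathfrak n_t)=\frac12(\dim\mathbb O_f+\dim\mathbb O_0)$. Independence of $t$ follows from (4.1) and Lemma 4.1.

*Step 2: $t$ near $1$.* Here $\mathfrak g(S\ge1)\subset\mathfrak n_t\subset\mathfrak g(S\ge\frac12)$. Since $(e+e_0,2S,f')$ is an $\mathfrak{sl}_2$-triple, the largest of these spaces is the datum defining $H_{f'}$, and the smallest is its radical. Lemma 4.1 gives $H(\mathfrak n_t,f')\simeq H_{f'}\otimes\beta\gamma^r$.

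*Step 3: $t$ near $0$.* Through the currents $\hat v$, the complex $C(\mathfrak u_0,f;M)$ and its coboundaries lie in the Kazhdan–Lusztig category of $\mathfrak s$, with grading $\Delta_x$. By (K2) for $\mathfrak g$ and for $\mathfrak s$, Lemma 2.3 applies to $C(\mathfrak u_0,f;M)\otimes\Phi(E^\natural)$. With (2.2), it gives
$$H_{f_0}H_f(M)\cong H\big(\mathfrak u_0\rtimes\mathfrak a;\ M\otimes\Phi(E)\otimes\Phi(E^\natural)\big).$$
The moment map is
$$\mu(v)=v+(f',v)+\Phi_v\quad(v\in\mathfrak u_0),\qquad \mu(a)=a+(f',a)+\Phi_a+\sigma(a)\quad(a\in\mathfrak a),$$
where $\sigma(a)\in\Phi(E)$.

Choose a homogeneous basis $v_1,v_2,\dots$ of the isotropic space $E(x_0>0)$, in order of nonincreasing $x_0$-degree. Apply Lemma 2.2 successively to $\Phi_{v_1},\Phi_{v_2},\dots$. Its hypotheses hold at the $i$-th step for two reasons:

- For $a\in\mathfrak a$, the bracket $[\mu(a)_\lambda\Phi_{v_i}]=\Phi_{[a,v_i]}$ is a combination of earlier $\Phi_{v_l}$, which have already been set to zero.
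- For $v$ in the remaining part of $\mathfrak u_0$, we have $[\mu(v)_\lambda\Phi_{v_i}]=\omega_f(v,v_i)$. This functional is nonzero on the remaining part of $E$, where we choose $q$.

At the end, the Lie algebra is $\mathfrak g(x\ge1)\oplus E(x_0\ge0)\oplus\mathfrak a$, which is $\mathfrak n_t$ for small $t>0$. The factor $\Phi(E)$ has become $\Phi(E(x_0=0))$. The image of $\sigma(a)$ in this factor has positive $x_0$-weight, so it is zero. The resulting complex is therefore $C(\mathfrak n_t,f';M)$. Steps 1–3 prove the isomorphism.

Finally,
$$\tfrac12\dim\mathbb O_{f'}=\dim\mathfrak g(S>\tfrac12)+\tfrac12\dim\mathfrak g(S=\tfrac12).$$
In $\mathfrak g=\mathfrak p\oplus\mathfrak g^f$, the summand $\mathfrak p$ contributes $\frac12\dim\mathbb O_f$ to the right side. If $\mathfrak g^f(S>0)\subset\mathfrak g^\natural$, then $\mathfrak g^f$ contributes $\frac12\dim\mathbb O_0$, so $r=0$. ∎

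## 7. Classical types

Let $L_a$ be the simple $\mathfrak{sl}_2$-module of dimension $a$, whose spin is $(a-1)/2$. A summand of $\mathfrak g$ of spin $s$ and $Z$-weight $z$ contributes one vector of $S$-degree $z-s$ to $\mathfrak g^f$.

**Proof of Corollary 3.** In case 1, write $U=\bigoplus_pL_{\lambda_p}$, with $\lambda_i=a$ and $\lambda_j=b$. Up to a scalar making it traceless, let $Z$ act on the $p$-th block by
$$z_p=\tfrac12(\lambda_p+\delta_{pi}-\delta_{pj}).$$
The smallest spin in $\operatorname{Hom}(L_{\lambda_q},L_{\lambda_p})$ is $\frac12|\lambda_p-\lambda_q|$, and it occurs once. We have $z_p-z_q-\frac12|\lambda_p-\lambda_q|\le1$, with equality exactly for $(p,q)=(i,j)$. So (V) holds.

In cases 2 and 3, write $U=(L_a\oplus L_a)\oplus U''$, where the two copies of $L_a$ are isotropic, dual to each other, and orthogonal to $U''$. Let $Z$ act on the three summands by $z,-z,0$. Take $z=\frac12$ in case 2 and $z=1$ in case 3.

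The positive $Z$-weight spaces of $\mathfrak g$ are $L_a\otimes U''$ in weight $z$, and $\Lambda^2L_a$ (for $\mathfrak{so}$) or $S^2L_a$ (for $\mathfrak{sp}$) in weight $2z$. The smallest spin in weight $2z$ is $0$ in case 2 and $1$ in case 3, and it occurs once. In case 3, $L_a\otimes U''$ has no spin $0$, because $a$ occurs exactly twice. So (V) holds in both cases.

In all three cases, $f_0$ is supported on the sum $U'$ of the two chosen blocks. The nilpotent element $f'|_{U'}$ lies in the Slodowy slice of $f|_{U'}$ and differs from $f|_{U'}$. So its Jordan type strictly dominates that of $f|_{U'}$.

On $U'$, the element $S$ has $a+1$ distinct eigenvalues in cases 1 and 2, and $a+2$ in case 3. Since $f'$ lowers these eigenvalues, this bounds its largest block. That determines the Jordan type in cases 1 and 2. In case 3 the only other candidate, $(a+1,a-1)$, violates the parity rule for $\mathfrak g(U')$.

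Every pair in [FKN, Table 1] has one of these forms, with orbit dimensions differing by $2$. So $r=0$. Their field $G^+$ is the generator attached to $u$. It is proportional to $G$, since $G$ is determined by its weights (§5) and a change of good grading preserves these weights (Lemma 4.2).

Finally, the dominance order is generated by the moves in case 1. Each factor $\beta\gamma$ is removed by one more rank-one reduction, since $H_\gamma(\beta\gamma)=\mathbb C$. Composing the reductions, and the embeddings, along a chain from $\lambda$ to $\mu$ proves the last assertion. ∎

**Proof of Corollary 4.** Use induction on $\ell$. Put $f=f_1$, $f_0=f_2+\dots+f_\ell$ and $U''=U_2\oplus\dots\oplus U_\ell$. We may assume $f_0\ne0$. Then all blocks of $f_1$ on $U_1$ have size at least $2$, so $\mathfrak g(U'')$ is a semisimple ideal of $\mathfrak g^\natural$. Thus $H_{f_0}$ is the same for $\mathfrak g(U'')$ and for $[\mathfrak g^\natural,\mathfrak g^\natural]$.

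Under the two commuting triples, every constituent of $\operatorname{End}U$ has spins $(s,s_0)$ with $s=0$ or $s_0\le s$. Hence $\mathfrak g^f(S>0)\subset\mathfrak g^\natural$, and Theorem 2 gives $H_{f_0}H_f\simeq H_{f+f_0}$.

The algebras and modules $H_f(M)$ lie in the Kazhdan–Lusztig category of $\mathfrak g(U'')$. On that category, $H_{f_\ell}\cdots H_{f_2}\simeq H_{f_0}$ by induction. ∎

## 8. The hypotheses cannot be dropped

Conjecture 3.3 of [FKN] makes three assumptions: $\mathfrak g^f\cap\mathfrak h$ and $\mathfrak g^f\cap\mathfrak n_+$ are lines, the first acts nontrivially on the second, and the generator $G$ attached to the second satisfies $G(z)G(w)\sim0$. It predicts that $H_G^0(\mathcal W^k(\mathfrak g,f))$ is the W-algebra of an orbit covering $\mathbb O_f$.

Take $\mathfrak g=\mathfrak{sp}(\mathbb C^2\otimes\mathbb C^3)$ and $f=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$, written in $3\times3$ blocks. This element has type $[2^3]$, and $\mathfrak g^\natural=\mathfrak{so}_3$. Let $(e_0,2x_0,f_0)$ be a triple spanning $\mathfrak g^\natural$, and let $G=\hat e_0$. The three assumptions hold for a Borel subalgebra making $x+\varepsilon x_0$ dominant.

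The orbit $\mathbb O_f$ has dimension $12$. It is covered by the orbits $[3,3]$ and $[4,1,1]$, both of dimension $14$.

**Proposition 8.1.** For every $k$, the algebra $H=H_G(\mathcal W^k(\mathfrak{sp}_6,f))$ is isomorphic to none of
$$\mathcal W^k(\mathfrak{sp}_6,[3,3]),\qquad \mathcal W^k(\mathfrak{sp}_6,[4,1,1]),\qquad \mathcal W^k(\mathfrak{sp}_6,[4,2])\otimes\beta\gamma .$$

The first two cases disprove the conjecture. The third is what Theorems 1 and 2 would predict for $f'=f+f_0$. Their hypotheses fail by a single vector: for $S=x+x_0$, the space $\mathfrak g^f(S\ge1)$ has dimension two.

*Proof.* Suppose $H$ is one of these algebras. By (K3), the spectrum $X_H$ of its $C_2$-algebra is an affine space of dimension $7$.

Apply Proposition 3.1 with $J=\hat x_0$ and $m=1$. It gives $\mathcal W^k(\mathfrak g,f)[G^{-1}]=H\otimes\Pi$. On $C_2$-algebras we obtain a Poisson surjection
$$\mathbb C[\Sigma_f][G^{-1}]\to\mathbb C[X_H\times T^*\mathbb C^\times].$$
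Both rings are domains of dimension $9$, so this is an isomorphism. Up to sign, $G$ is the function $(e_0,\cdot)$ on $\Sigma_f$. By (K3), the locus of Poisson rank at most $2$ is
$$X=\{w\in\Sigma_f:\ (e_0,w)\ne0,\ \dim\mathbb O_w\le14\}.$$
Under the isomorphism, $X$ is the product of $T^*\mathbb C^\times$ with the rank-zero locus of $X_H$. In the first two cases, that locus is connected, by the contracting action on a Slodowy slice. In the third case it is empty. We show that $X$ has at least two connected components.

Put $Y=f+f_0+\mathbb Ce_0+\mathfrak g^e(x=1)$. Let $B_0\subset SO_3$ be the Borel subgroup with Lie algebra $\mathbb Cx_0+\mathbb Ce_0$. Its action identifies $B_0\times Y$ with $\{w\in\Sigma_f:(e_0,w)\ne0\}$, as one sees on the $\mathfrak{so}_3$-component. So $X\cong B_0\times(X\cap Y)$.

The $x_0$-weights on $\mathfrak g^e(x=1)\cong S^2\mathbb C^3$ are at least $-2$. Hence the action $w\mapsto\tau^{1+\operatorname{ad}S}w$ has nonnegative weights on $Y$. It preserves the closed subset $X\cap Y$. Letting $\tau\to0$ retracts $X\cap Y$ onto its intersection with the fixed line
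$$w_s=\begin{pmatrix}\nu&s\nu^2\\1&\nu\end{pmatrix},\qquad s\in\mathbb C,$$
where $\nu$ is the matrix of $f_0$ on $\mathbb C^3$. Direct computation gives
$$w_s^3=(s+3)\begin{pmatrix}0&0\\\nu^2&0\end{pmatrix},\qquad w_s^4=0,\qquad \ker w_s\cong\ker\big((s-1)\nu^2\big).$$
So $w_s$ has type $[4,1,1]$ for $s=1$ and type $[3,3]$ for $s=-3$. For all other $s$ it has type $[4,2]$, whose orbit has dimension $16$. Thus $X\cap Y$ retracts onto two points, a contradiction. ∎
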